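\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}

\newcommand{\ep}{\epsilon}
\newcommand{\vl}{\vec{\lambda}}
\newcommand{\vm}{\vec{\mu}}
\newcommand{\va}{\vec{a}}
\newcommand{\vr}{\vec{r}}
\newcommand{\vs}{\vec{s}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fL}{\mathfrak{L}}
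\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Add}{\mathsf{A}}
\newcommand{\Rem}{\mathsf{R}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\NO}[1]{{:}#1{:}}

\title[Characters of the $W_N$-algebra in positive characteristic]{Kac matrix and irreducible characters of the $W_N$-algebra in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Virasoro algebra, $W$-algebra, modular representation, AGT correspondence}

\begin{document}

\begin{abstract}
We prove that the AGT correspondence holds with $\ZZ_{(p)}$ coefficients, and use it to compute the rank of the Kac matrix of the $W_N$-algebra modulo $p$. When the coupling constant lies outside the prime field, we obtain a closed character formula for a family of irreducible modules which contains the vacuum. For $N=2$ our results give the characters of all but finitely many irreducible highest weight Virasoro modules in each characteristic $p\geq5$.
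\end{abstract}

\maketitle

\section{Introduction}

In 1979, Kac announced the determinant of the contravariant form on Verma modules of the Virasoro algebra \cite{Kac}. The main purpose of such a determinant is to find the rank of the form, that is, the character of the irreducible module. Over $\mathbb{C}$ this was achieved by Feigin and Fuchs \cite{FF}. For $W$-algebras it was achieved by Arakawa \cite{Ar}, following Frenkel, Kac and Wakimoto \cite{FKW}.

The AGT correspondence \cite{AGT} relates the same modules to instanton moduli spaces \cite{SV,MO}. It provides the AFLT basis \cite{AFLT}, which consists of generalized Jack functions. A version over polynomial rings in characteristic zero is proved in \cite{BFN}. For the $q$-deformed algebra, Ohkubo \cite{Oh} computed the Kac determinant together with its exact prefactor, and identified singular vectors with members of the AFLT basis. In the undeformed limit this prefactor becomes a product of factorials. Modulo a prime $p$, the determinant therefore vanishes identically from degree $p$ on, and it no longer locates the singular vectors.

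Few irreducible characters are known in characteristic $p$. For affine Lie algebras there are the basic representation \cite{DKK} and modules at the critical level \cite{Ma,AW}. The Heisenberg algebra is treated in \cite{LM}, and the Virasoro algebra at $c=1/2$ in \cite{DR}. Singular vectors of degree $2p$ in the Virasoro vacuum module were found in \cite{JLM,Gr}. Dhillon and Losev \cite{DL} showed that affine Lie algebras acquire a large center at non-critical levels, and they expect the modular category $\mathcal{O}$ to be of a double affine nature.

Here we solve the character problem for the Virasoro algebra outside a finite set of highest weights. Put
\begin{equation}
f(q):=\prod_{p\nmid n}\frac{1-q^{pn}}{1-q^n},\qquad
h_{r,s}:=\frac{(rt-s)^2-(t-1)^2}{4t}.
\end{equation}
Characters are graded dimensions, normalized to begin with $1$.

\medskip
\noindent\textbf{Theorem} (Corollary \ref{cor:Vir}).
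Let $L(c,h)$ be the irreducible highest weight Virasoro module over an algebraically closed field of characteristic $p\geq5$. Write $c=13-6t-6t^{-1}$. If $t\notin\Fp$ and $1\leq r,s\leq p-1$, then
\begin{equation}\label{eq:Vir}
\ch L(c,h_{r,s})=\frac{(q^p;q^p)_\infty^2}{(q;q)_\infty}\cdot
\frac{\sum_{m\in\ZZ}\bigl(q^{p^2m^2+pm(r-s)}-q^{(pm+r)(pm+s)}\bigr)}
{(q^{pr},q^{p(p-r)},q^{p^2};q^{p^2})_\infty\,(q^{ps},q^{p(p-s)},q^{p^2};q^{p^2})_\infty}.
\end{equation}
In all other cases $\ch L(c,h)=f(q)$, except possibly when $t\in\Fp$ and $h=h_{r,s}$ for some integers $r,s$.
\medskip

The exception concerns at most $(p+1)^2/4$ pairs $(c,h)$. Formula \eqref{eq:Vir} is the character of a formal minimal model of type $(p,p)$, divided by two Andrews--Gordon products in $q^p$. We prove a formula of this shape for every $N<p$, for highest weights in a pair of fundamental alcoves (Theorem \ref{thm:char}). It includes the character of the simple vertex algebra $W_N$.

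The starting point is an integral form of the AGT correspondence (Theorem \ref{thm:AGT}). It expresses the character at an arbitrary highest weight through intersection forms modulo $p$. The cases not reached by Theorem \ref{thm:char} are covered only by this geometric formula, and we do not obtain closed expressions for them. They include the degenerate weights with $t\in\Fp$, and thus the reductions of minimal models.

The integral form is obtained by comparing leading terms of Kac determinants, as in the computation of the prefactor in \cite{Oh}. We then localize to the fixed points of a finite $p$-group. This is a modular version of Nakajima's construction of simple modules \cite{Na}, in the spirit of Smith theory \cite{RW}. Next we prove a linkage principle for the contents of singular vectors in the AFLT basis. It reduces the problem to a moduli space independent of $p$, whose intersection form turns out to be the Shapovalov form of the basic representation of $\widehat{\mathfrak{sl}}_N$.

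Section \ref{sec:main} introduces the algebra and states the theorems. Theorem \ref{thm:AGT} is proved in Section \ref{sec:AGT}. Section \ref{sec:sing} treats singular vectors and the linkage principle, and Section \ref{sec:char} completes the proof of Theorem \ref{thm:char}. The appendices collect what we use about instanton moduli spaces and Jack functions.

\subsection*{Notation of partitions}
Rows and columns are numbered from $0$, so the boxes of $\lambda=(\lambda_0,\lambda_1,\ldots)$ are the $(x,y)$ with $0\leq x<\lambda_y$. We write $\lambda'$ for the transpose, $\ell(\lambda)$ for the length, $m_j(\lambda)$ for the multiplicity of $j$, and $z_\lambda=\prod_j j^{m_j}m_j!$. The sets of addable and removable boxes are $\Add(\lambda)$ and $\Rem(\lambda)$. For an $N$-tuple $\vl=(\lambda^{(1)},\ldots,\lambda^{(N)})$, the \emph{content} of $(x,y)\in\lambda^{(i)}$ is $a_i+x\ep_1+y\ep_2$. We use $(z_1,\ldots,z_k;q)_\infty=\prod_i\prod_{n\geq0}(1-z_iq^n)$.

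\section{Characters of the $W_N$-algebra in characteristic $p$}\label{sec:main}

Fix a prime $p>\max(N,3)$. Put
\[
R:=\ZZ_{(p)}[\ep_1^{\pm1},\ep_2^{\pm1},a_1,\ldots,a_N],\quad
\ep:=\ep_1+\ep_2,\quad \kappa:=-\ep_1\ep_2,\quad t:=-\ep_1/\ep_2,
\]
and let $K$ be the fraction field of $R$. Consider bosons with
\begin{equation}
[b^{(i)}_n,b^{(j)}_m]=\kappa\, n\,\delta_{i,j}\delta_{n+m,0}\qquad(1\leq i,j\leq N)
\end{equation}
acting on the Fock module $\cF=R[b^{(i)}_{-n}\mid n>0]\ket{\va}$. We write $b_n=\sum_ib^{(i)}_n$.

\begin{definition}
Set $\beta^{(i)}(z)=a_i+\sum_{n\neq0}b^{(i)}_nz^{-n}$ and $\theta=z\partial_z$. Define $X^{(k)}(z)=\sum_nX^{(k)}_nz^{-n}$ by
\begin{equation}\label{eq:Miura}
\NO{(\ep\theta+\beta^{(1)}(z))\cdots(\ep\theta+\beta^{(N)}(z))}=\sum_{k=0}^NX^{(k)}(z)(\ep\theta)^{N-k}.
\end{equation}
Let $\cA(N)$ be the algebra generated by the $X^{(k)}_n$. The PBW vectors are
\[
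\ket{X_{\vl}}=X_{-\vl}\ket{\va},\qquad
X_{-\vl}=X^{(1)}_{-\lambda^{(1)}_0}X^{(1)}_{-\lambda^{(1)}_1}\cdots X^{(N)}_{-\lambda^{(N)}_0}X^{(N)}_{-\lambda^{(N)}_1}\cdots .
\]
\end{definition}

This is the $W$-algebra of $\mathfrak{gl}_N$, the product of the $W_N$-algebra and the $U(1)$ boson $b_n$. It is the undeformed version of the algebra of \cite{Oh}. The mode $X^{(k)}_0$ acts on $\ket{\va}$ by the elementary symmetric polynomial $e_k(\va)$.

\begin{definition}
Specialize $R\to\kk$, where $\kk$ is a field of characteristic $p$. Let $L(\va)$ be the irreducible graded quotient of $\cA(N)\ket{\va}\subset\cF\otimes\kk$, and put $\ch L(\va)=\sum_n\dim L(\va)_n\,q^n$.
\end{definition}

\begin{example}\label{ex:small}
For $N=1$ the singular vectors of $\cF\otimes\kk$ are the polynomials in $b_{-n}^p$ $(p\nmid n)$ and $b_{-pn}$, and $\ch L(a_1)=f(q)$; see \cite{LM}. For $N=2$ define $L_n$ by
\[
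4\kappa\sum_nL_nz^{-n}=\NO{X^{(1)}(z)^2}-4X^{(2)}(z)+2\ep\,\theta X^{(1)}(z)-\ep^2 .
\]
The $L_n$ commute with the $b_n$ and generate the Virasoro algebra, with $c=13-6t-6t^{-1}$ and highest weight $h=((a_1-a_2)^2-\ep^2)/4\kappa$. Hence $\ch L(\va)=f(q)\ch L(c,h)$.
\end{example}

Let $\cM(N,n)$ be the instanton moduli space with its torus $T$ (Appendix \ref{app:moduli}). The characters of $T$ are the integral linear forms in $\ep_1,\ep_2,a_i$. Using equivariant cohomology with compact support, put
\[
\cH:=\bigoplus_nH^*_{T,c}(\cM(N,n);\ZZ)\otimes_{H_T^*(\mathrm{pt})}R,\qquad
(\alpha,\alpha'):=(-1)^{Nn}\int_{\cM(N,n)}\alpha\alpha' .
\]
The AGT correspondence (Fact \ref{fact:AGT}) identifies $\cF\otimes K$ with $\cH\otimes K$.

\begin{theorem}\label{thm:AGT}
(1) The vectors $\ket{X_{\vl}}$ form an $R$-basis of $\cH$.

(2) Given $R\to\kk$, let $\Gamma\subset T$ be the common kernel of the characters which specialize to $0$. Then $\dim L(\va)_n$ is the rank of the intersection form on $H^*_c(\cM(N,n)^\Gamma;\kk)$.
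\end{theorem}

Call $\vr\in\ZZ^N$ an \emph{alcove point} if $r_1<\cdots<r_N<r_1+p$. For alcove points $\vr,\vs$ define
\begin{align}
M_{\vr,\vs}(q)&:=\frac{1}{(q;q)_\infty^{N-1}}\sum_{\sigma\in\mathfrak{S}_N}\ \sum_{\substack{\vec m\in\ZZ^N\\ m_1+\cdots+m_N=0}}
\sgn(\sigma)\,q^{\frac12(\|\sigma\vr+p\vec m-\vs\|^2-\|\vr-\vs\|^2)},\\
G_{\vr}(q)&:=\frac{(q^p;q^p)_\infty^{N-1}}{(q;q)_\infty^{N-1}}\prod_{i<j}(q^{r_j-r_i},q^{p-r_j+r_i};q^p)_\infty .
\end{align}
The first series is the minimal series character of \cite{FKW} with the coprime pair replaced by $(p,p)$. The second is a character of the minimal model of type $(N,p)$. Put $\Lambda:=\Fp\ep_1+\Fp\ep_2\subset\kk$.

\begin{theorem}\label{thm:char}
(1) The character $\ch L(\va)$ is invariant under permutations and common shifts of the $a_i$. It is the product of the characters attached to the subtuples of $\va$ lying in the different cosets of $\Lambda$.

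Suppose now that $t\notin\Fp$ and $a_i=r_i\ep_1+s_i\ep_2$ with integers $r_i,s_i$.

(2) If all $r_i$ are congruent modulo $p$, or all $s_i$ are, then $\ch L(\va)=f(q)^N$.

(3) If $\vr$ and $\vs$ are alcove points, then
\begin{equation}\label{eq:main}
\ch L(\va)=f(q)\,\frac{M_{\vr,\vs}(q)}{G_{\vr}(q^p)\,G_{\vs}(q^p)}.
\end{equation}
\end{theorem}

The factor $f(q)$ in \eqref{eq:main} is the $U(1)$ part. The vacuum module is the case $r_i=s_i=i$.

\begin{corollary}\label{cor:Vir}
Let $p\geq5$, let $\kk$ be algebraically closed, and let $c=13-6t-6t^{-1}$. If $h\neq h_{r,s}$ for all integers $r,s$, then $\ch L(c,h)=f(q)$. If $t\notin\Fp$, then $\ch L(c,h_{r,s})$ equals $f(q)$ when $p\mid rs$, and is given by \eqref{eq:Vir} when $1\leq r,s\leq p-1$.
\end{corollary}

\begin{proof}
In Example \ref{ex:small} take $\ep_1=t$, $\ep_2=-1$ and $a_1=0$. Every $h$ arises from some $a_2$, and $a_2=rt-s$ gives $h_{r,s}$. The three statements are the three parts of Theorem \ref{thm:char}.
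\end{proof}

\begin{example}
For $t\notin\Fp$ the simple Virasoro vertex algebra has character
\[
\frac{1-q-q^{(p-1)^2}+2q^{p^2}-\cdots}{(q;q)_\infty}\prod_{n\not\equiv0,\pm1\ (\mathrm{mod}\ p)}(1-q^{pn})^2 .
\]
Thus the radical of the vacuum module begins in degree $2p$, where it has dimension $2$. This agrees with the vector $L_{-2}^p\ket{0}$ of \cite{JLM} and the additional singular vector of \cite{Gr}.
\end{example}

\section{Proof of Theorem \ref{thm:AGT}}\label{sec:AGT}

The fields $b^{(i)}(z)=z^{-1}(\beta^{(i)}(z)+(N-i)\ep)$ make $\cF$ a module over the Heisenberg vertex algebra $\pi$, taken over $R^\circ=\ZZ_{(p)}[\ep_1^{\pm1},\ep_2^{\pm1}]$. Multiplying \eqref{eq:Miura} by $z^{-N}$ gives the usual Miura transformation
\[
\NO{(\ep\partial+b^{(1)}(z))\cdots(\ep\partial+b^{(N)}(z))}=\sum_kW^{(k)}(z)(\ep\partial)^{N-k},\qquad W^{(k)}\in\pi .
\]
The difference $X^{(k)}_n-W^{(k)}_n$ is a $\ZZ[\ep]$-combination of the $W^{(l)}_n$ with $l<k$.

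\begin{lemma}\label{lem:order}
(1) The $R^\circ$-span $\cW\subset\pi$ of the ordered monomials $W^{(k_1)}_{(-n_1-1)}\cdots W^{(k_l)}_{(-n_l-1)}\mathbf{1}$ $(n_i\geq0)$ is a vertex subalgebra.

(2) Let $u$ be a vector of lowest degree in a graded $\cW$-module. Any product of modes applied to $u$ is a combination of the vectors $X_{-\vl}\prod_k(X^{(k)}_0)^{m_k}u$, with coefficients in $R^\circ$ independent of $u$ and of the module. The zero modes commute on $u$.
\end{lemma}

\begin{proof}
Over the fraction field, (1) is known \cite{FL,AM}. Filter $\pi$ by the polynomial degree in the bosons. The leading terms of our monomials are monomials in the divided derivatives of $e_k(b^{(1)},\ldots,b^{(N)})$. These derivatives are algebraically independent over any field, since their Jacobian matrix is block triangular with diagonal blocks of Vandermonde determinant. So the monomials stay independent over every residue field. Hence $\cW$ is a direct summand of $\pi$, and (1) follows.

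By (1), the commutator of modes of $W^{(k)}$ and $W^{(l)}$ is a locally finite sum of products of modes whose upper indices add up to less than $k+l$. Induction on this sum gives the reordering in (2). In particular $[X_0^{(k)},X_0^{(l)}]$ acts on $u$ as a universal ordered polynomial in the zero modes. This polynomial kills $\ket{\va}$, so it is zero.
\end{proof}

Define the operator $D$ on $\cF$ by
\begin{align}\label{eq:D}
\kappa D={}&\sum_i\Bigl\{\frac12\sum_{m,n>0}\bigl(b^{(i)}_{-m-n}b^{(i)}_mb^{(i)}_n+b^{(i)}_{-m}b^{(i)}_{-n}b^{(i)}_{m+n}\bigr)
+\sum_{n>0}\Bigl(a_i+\frac{n-1}{2}\ep\Bigr)b^{(i)}_{-n}b^{(i)}_n\Bigr\}\\
&+\ep\sum_{i<j}\sum_{n>0}n\,b^{(i)}_{-n}b^{(j)}_n.\nonumber
\end{align}
We say that an operator is \emph{generated} by a set of operators if, in any bounded range of degrees, it agrees with a polynomial over $R$ in them and in the projections onto graded pieces.

\begin{lemma}\label{lem:gen}
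The sets $\{X^{(k)}_n\}$ and $\{b_{-1},b_1,D\}$ generate each other.
\end{lemma}

\begin{proof}
Put $X^{(k)}=0$ for $k>N$. By \eqref{eq:Miura} and Newton's identity, the field $\Omega=X^{(3)}-\NO{X^{(1)}X^{(2)}}+\frac13\NO{(X^{(1)})^3}$ equals
$\frac13\sum_i\NO{(\beta^{(i)})^3}-\ep\sum_{i<j}\beta^{(i)}\theta\beta^{(j)}$ up to a total $\theta$-derivative. Taking the zero mode gives
\begin{equation}\label{eq:DW}
2\kappa D=\Omega_0+\ep\sum_{n>0}n\,b_{-n}b_n-\ep\kappa\deg-\frac13\sum_ia_i^3 .
\end{equation}
This proves one direction.

Conversely, the states of $\cW$ all of whose modes are generated by $b_{\pm1},D$ form a vertex subalgebra $\cW'$. Let $\sL_n$ be the modes of the conformal vector
\[
(2\kappa)^{-1}\bigl(W^{(1)}_{(-1)}W^{(1)}-2W^{(2)}+(N-1)\ep\,\partial W^{(1)}\bigr).
\]
We have $[\sL_m,b_n]=-nb_{m+n}$ for $m+n\neq0$. From \eqref{eq:DW} we get $[D,b_n]\in-\kappa n\sL_n+Rb_n$ for $n\neq0$. Hence we obtain $\sL_{\pm1}$, $b_{\pm2}$ and $\sL_{\pm2}$ in turn. The coefficients in $[\sL_n,\sL_1]=(n-1)\sL_{n+1}$ and $[\sL_{n-1},\sL_2]=(n-3)\sL_{n+1}$ are not both divisible by $p$, and likewise for negative modes. So we obtain all $\sL_n$, and then all $b_n$. Thus $W^{(1)},W^{(2)}\in\cW'$.

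Let $N\geq3$. Now \eqref{eq:DW} gives $W^{(3)}_0$. By Lemma \ref{lem:order}, $[\sL_m,W^{(3)}_n]\equiv(2m-n)W^{(3)}_{m+n}$ modulo modes of $\cW'$. We obtain $W^{(3)}_m$ from $[\sL_m,W^{(3)}_0]$ if $p\nmid m$, and from $[\sL_1,W^{(3)}_{m-1}]$ otherwise. Finally, for $3\leq k<N$, the leading term of $W^{(3)}_{(1)}W^{(k)}$ is
\[
\kappa\sum_i\partial_ie_3\,\partial_ie_k=-\kappa(k+1)e_{k+1}+(\text{a polynomial in }e_1,\ldots,e_k).
\]
So its expansion in ordered monomials contains $W^{(k+1)}$ with a unit coefficient, and the other monomials involve only $W^{(1)},\ldots,W^{(k)}$. By induction $\cW'=\cW$.
\end{proof}

The first line of \eqref{eq:D} is diagonal on the products $\prod_iP_{\lambda^{(i)}}$ of Jack functions with parameter $t$ in the power sums $-b^{(i)}_{-n}/\ep_2$. The second line moves degree from the $j$-th boson to the $i$-th boson, $i<j$. Hence $D$ has a unique eigenvector $\ket{P_{\vl}}\in\cF\otimes K$ equal to this product plus terms of other multidegrees. These vectors form the AFLT basis. With $\gamma$ running over the contents of $\vl$, put
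\[
Y_{\vl}(u)=\prod_i(u-a_i)\prod_\gamma\frac{(u-\gamma-\ep_1)(u-\gamma-\ep_2)}{(u-\gamma)(u-\gamma-\ep)} .
\]

\begin{fact}[{\cite[Chapters 12--14]{MO}, \cite{SV,Ts}}]\label{fact:AGT}
There is a graded isomorphism $\cF\otimes K\cong\cH\otimes K$ which sends $\ket{\va}$ to $1$ and $\ket{P_{\vl}}$ to a multiple of the class of the fixed point $\vl$. The operator $D$ becomes multiplication by the first Chern class of the dual tautological bundle, with eigenvalue $\sum\gamma$. Up to units of $R$, the operators $b_{-1}$ and $b_1$ are given by the correspondence which adds one point at the origin. In particular they preserve $\cH$, and they add and remove one box. They are mutually adjoint, and
\begin{equation}\label{eq:psi}
\Bigl(1+\frac{\ep}{\kappa}\bigl[b_1,(u-\ad D)^{-1}b_{-1}\bigr]\Bigr)\ket{P_{\vl}}=\frac{Y_{\vl}(u+\ep)}{Y_{\vl}(u)}\ket{P_{\vl}} .
\end{equation}
\end{fact}

We also use the operator $Q(u)$ with eigenvalues $\prod_\gamma(u-\gamma)$. It is multiplication by a Chern polynomial, so its coefficients preserve $\cH$ and are self-adjoint.

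\begin{proof}[Proof of Theorem \ref{thm:AGT} (1)]
The PBW vectors lie in $\cH$ by Lemma \ref{lem:gen}. In degree $n$ we compare their Gram determinant with that of a basis of $\cH$. The ratio is the square of the determinant of the transition matrix. It therefore suffices to show that for both determinants the part of top degree in $\va$ is, up to a unit,
\begin{equation}\label{eq:top}
\prod_{|\vl|=n}\prod_iz_{\lambda^{(i)}}\cdot\prod_{i<k}(a_i-a_k)^{2\ell_n},\qquad \ell_n:=\sum_{|\vl|=n}\ell(\lambda^{(1)}).
\end{equation}

For $m>0$ the top part of $X^{(k)}_{-m}$ is $\sum_i(\partial e_k/\partial a_i)\,b^{(i)}_{-m}$. So the determinant of the PBW vectors with respect to boson monomials has top part $\pm\prod_{i<k}(a_i-a_k)^{\ell_n}$. In particular they are a $K$-basis.

Let $\cF'$ be the Fock module with $\va$ in reverse order. By Lemma \ref{lem:order} (2), matching PBW vectors gives a module isomorphism $\cF\otimes K\cong\cF'\otimes K$. It commutes with $D$ by \eqref{eq:DW}. Pair $\cF$ with $\cF'$ so that $b^{(i)}_n$ is adjoint to $b^{(N+1-i)}_{-n}$. Then $D$ is adjoint to $D$, and $b_1$ to $b_{-1}$. Since these operators generate the module from $\ket{\va}$, this pairing is the form of $\cH$. On boson monomials it is diagonal with entries $\prod_iz_{\lambda^{(i)}}\kappa^{\ell(\lambda^{(i)})}$. This proves \eqref{eq:top} for the PBW vectors.

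By Appendix \ref{app:moduli}, the Gram determinant of $\cH$ is $\pm\prod_{\vl}e(T^+_{\vl})/e(T^-_{\vl})$. We use the chamber $\ep_1\gg a_N\gg\cdots\gg a_1\gg\ep_2>0$ and the pairs of weights $w,\ep-w$ in \eqref{eq:weights}. No pair has two negative members. Among the pairs involving $a_i,a_k$ with $i<k$, both members are positive exactly for the boxes of $\lambda^{(i)}$ with $x=\lambda^{(k)}_y$ and the boxes of $\lambda^{(k)}$ with $x=\lambda^{(i)}_y-1$. There is one such box for each row of $\lambda^{(i)}$. So these pairs contribute $\pm(a_i-a_k)^{2\ell_n}$ to the top part.

The pairs with $i=k$ contribute a product of Gram determinants for $N=1$. For $N=1$, the product $d=\prod_\lambda e(T^+_\lambda)$ is the determinant of restriction to the fixed points, so up to sign it does not depend on the chamber. The chambers $\ep_1\gg\ep_2>0$ and $\ep_2\gg\ep_1>0$ give, up to units,
\[
d=\prod_\lambda\Bigl(\prod_jm_j(\lambda)!\prod_{\text{boxes}}w\Bigr)=\prod_\lambda\Bigl(\prod_jm_j(\lambda')!\prod_{\text{boxes}}(\ep-w)\Bigr).
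\]
Hence the Gram determinant $d^2/\prod_\lambda e(T_\lambda)$ is a unit times $\prod_\lambda\prod_jm_j!^2$. This equals $\prod_\lambda z_\lambda$, by the classical identity $\prod_\lambda\prod_jm_j!=\prod_\lambda\prod_jj^{m_j}$ for partitions of a fixed size. This proves \eqref{eq:top} for $\cH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AGT} (2)]
By (1) and Lemma \ref{lem:gen}, the module $\cH_\kk=\cH\otimes\kk$ is generated from $\ket{\va}$ by $b_{\pm1}$ and $D$. By adjointness, its maximal proper graded submodule is the radical of the form, and the quotient is $L(\va)$.

A character of $T$ is trivial on $\Gamma$ exactly when it specializes to $0$. Consider the pushforward $\iota_*$ from $\cM^\Gamma$ to $\cM$. In the bases given by the cells it is triangular, and its diagonal entries are products of characters nontrivial on $\Gamma$. So it is an isomorphism after localizing $R$ at the kernel of $R\to\kk$.

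The torus acts on $\cM^\Gamma$ through $T/\Gamma$, all of whose characters specialize to $0$. Hence $H^*_{T,c}(\cM^\Gamma)\otimes\kk=H^*_c(\cM^\Gamma;\kk)$. Finally $\int\iota_*\alpha\cdot\iota_*\alpha'=\int\alpha\alpha'e(\mathcal{N})$, where $\mathcal{N}$ is the normal bundle. The class $e(\mathcal{N})$ specializes to an invertible class, so it does not change the rank.
\end{proof}

This proof also gives a finer statement. Let $v(\vl)$ be the multiset of contents of $\vl$ in $\kk$. We regard it as an element of the group ring $\ZZ[\kk]$ with basis $e^\gamma$. The decomposition $\cM^\Gamma=\bigsqcup_v\cM^\Gamma(v)$ splits $\cH_\kk$ and $L(\va)$ into orthogonal \emph{weight spaces}. These are the joint generalized eigenspaces of $Q(u)$, and
\begin{equation}\label{eq:rank}
\dim L(\va)_v=\text{the rank of the intersection form on }H_c^*(\cM^\Gamma(v);\kk).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:char} (1)]
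Permutations and common shifts of the $a_i$ do not change $\cM^\Gamma$ up to isomorphism. The subgroup of $\Gamma$ on which $\ep_1,\ep_2$ are trivial splits the ADHM data according to the cosets of $\Lambda$. So $\cM^\Gamma$ is the product of the fixed loci for the subtuples, and the K\"unneth formula applies. It also respects weights.
\end{proof}

\section{Singular vectors and the linkage principle}\label{sec:sing}

From now on $t\notin\Fp$ and $a_i=r_i\ep_1+s_i\ep_2$. We identify $\Lambda$ with $\Fp^2$, so weights are functions $v(x,y)$ on a discrete torus. Write $|v|=\sum v(x,y)$ and $\nabla=(1-e^{\ep_1})(1-e^{\ep_2})$. With formal monomials $\bx^v$, define
\[
\chi_{\va}=\sum_v\dim L(\va)_v\,\bx^v,\qquad
\Phi_{\va}=\prod_{i=1}^N\chi_{a_i},\qquad
Z_{\va}=\sum_{\vl}\bx^{v(\vl)} .
\]
Here $\chi_{a_i}$ refers to $N=1$. By \eqref{eq:rank} these series depend only on $p,\vr,\vs$, and not on $\kk$ or $t$.

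We write $\va\xrightarrow{v}\va'$ if $\sum_ie^{a_i}-\sum_ie^{a'_i}-\nabla v$ is invariant under multiplication by $e^{\ep}$. This relation is transitive, with the weights $v$ adding. Translation by $\ep$ has orbits of size $p>N$. Hence $\va'$ lies in $\Lambda^N$, and it is determined up to order by $\va$ and $v$. Moreover $\nabla v$, and any $e^\ep$-invariant element of total sum zero, have vanishing row and column sums. So $\va'$ has the same multisets $\{r_i\}$ and $\{s_i\}$ modulo $p$ as $\va$.

\begin{lemma}\label{lem:comp}
We have $\Phi_{\va}=\sum_vm_v\,\bx^v\chi_{\va'}$ with integers $m_v\geq0$ and $m_0=1$. The sum runs over weights $v$ occurring in $Z_{\va}$ for which there is $\va'$ with $\va\xrightarrow{v}\va'$.
\end{lemma}

\begin{proof}
We may take $\kk$ algebraically closed. Deform $a_i$ to $a_i+i\zeta$ over $\kk[\zeta]_{(\zeta)}$, divide $\cH$ by the radical of its form, and put $\zeta=0$. By the proof of Theorem \ref{thm:char} (1), this gives a weight-graded quotient of $\cH_\kk$ with character $\Phi_{\va}$. It suffices to show that each nonzero weight-graded subquotient $U$ of $\cH_\kk$ has a weight-graded subquotient of character $\bx^v\chi_{\va'}$, where $\va\xrightarrow{v}\va'$ and $|v|$ is the lowest degree of $U$.

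Let $b^\gamma_{-1}$ and $b^\gamma_1$ be the components of $b_{-1}$ and $b_1$ which add and remove a box of content $\gamma$. They are the generalized eigencomponents for $\ad D$. By \eqref{eq:DW} they depend only on the structure of graded module. Words in $b^\gamma_{\pm1}$ and $D$ are homogeneous for the weight grading.

Consider the algebra by which words of degree zero act on the lowest piece of $U$. By Lemmas \ref{lem:order} and \ref{lem:gen}, it is commutative and generated by the $X_0^{(k)}$. Its homogeneous elements of nonzero weight are nilpotent. So it has a common eigenvector $u$ of some weight $v$, and we write the eigenvalues of the $X_0^{(k)}$ as $e_k(\va')$.

In the submodule generated by $u$, the maximal graded submodule consists of the vectors which no word sends to a nonzero multiple of $u$. It is therefore weight-graded. By Lemma \ref{lem:order} (2) the quotient is $L(\va')$. Its weight spaces are spanned by words applied to $u$, so its character is $\bx^v\chi_{\va'}$. Finally, evaluate the operator in \eqref{eq:psi} on $u$, once in $\cH_\kk$ and once in $L(\va')$. Comparing zeros and poles gives $\va\xrightarrow{v}\va'$.
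\end{proof}

For a series in $\bx$, a bar denotes the specialization $\bx^v\mapsto\prod_{x,y}\sy_x^{v(x,y)}$, which remembers only the column sums. Put $\sy_{r,n}=\sy_r\sy_{r+1}\cdots\sy_{r+n-1}$, with indices modulo $p$. Call the columns $r_1,\ldots,r_N$ and the rows $s_1,\ldots,s_N$ \emph{marked}.

\begin{lemma}\label{lem:lower}
Coefficientwise,
\begin{equation}\label{eq:lower}
\bar\chi_{\va}\ \geq\ \prod_{i=1}^N\ \prod_{\substack{n\geq1\\ r_i+n\text{ unmarked}}}\bigl(1+\sy_{r_i,n}+\cdots+\sy_{r_i,n}^{p-1}\bigr),
\end{equation}
with equality for $N=1$. The same holds for rows.
\end{lemma}

\begin{proof}
We first work in characteristic zero with indeterminate $a_i$. Put $\ep_1=1$, $\ep_2=-\tau^2$ and $b^{(i)}_n=\tau\tilde b^{(i)}_n$. Let $R_0=\ZZ_{(p)}[\tau,\va]$, and let $O$ be its local ring at the prime $(\tau)$. Let $\tilde\cH$ be the $R_0$-span of the vectors $\tau^{-\sum_i\ell(\lambda^{(i)})}\ket{X_{\vl}}$.

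For $n>0$, the operator $X^{(k)}_{-n}/\tau$ is polynomial in $\tau$, and at $\tau=0$ it is a linear form in the $\tilde b^{(i)}_{-n}$. These $N$ linear forms are independent over $\mathbb{Q}(\va)$, as their top parts show. Let $\sV_n$ be their $\ZZ_{(p)}[\va]$-span. Then
\[
\tilde\cH\otimes O=O[\tilde b^{(i)}_{-n}],\qquad
\tilde\cH/\tau=\operatorname{Sym}\Bigl(\bigoplus_n\sV_n\Bigr).
\]
The description of the form as a pairing of $\cF$ with $\cF'$ shows that it is $R_0$-valued on $\tilde\cH$. At $\tau=0$ it is obtained from its restrictions to the $\sV_n$ by Wick's formula.

By Lemma \ref{lem:Jack}, suitably scaled products of Jack functions form an $O$-basis which reduces to the monomials in $\tilde b$. The operator $D$ has entries in $O$, and its diagonal entries in different multidegrees differ by units of $O$. So suitably scaled vectors $\ket{P_{\vl}}$ also form an $O$-basis. Hence $Q(u)$ preserves $\tilde\cH\otimes O$. It preserves $\tilde\cH[\tau^{-1}]$ by Theorem \ref{thm:AGT} (1), and therefore it preserves $\tilde\cH$.

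At $\tau=0$, the operator $D$ is the derivation which acts on the span of the $\tilde b^{(i)}_{-n}$ by $nA_n+\binom n2$. Here $A_n$ is upper triangular, with diagonal entries $a_i$ and all entries above the diagonal equal to $n$. By uniqueness, $\ket{P_{\vl}}$ reduces to a product of eigenvectors of the $A_n$, one for each row of $\vl$. Hence $Q(u)$ acts on $\tilde\cH/\tau$ as a ring homomorphism, given on $\sV_n$ by $\prod_{x=0}^{n-1}(u-x-A_n)$.

Let $p\nmid n$. Since $D$ preserves $\tilde\cH$, the matrix $A_n$ preserves $\sV_n$, and it is self-adjoint there. The vector $\tilde b_{-n}=\sum_i\tilde b^{(i)}_{-n}$ lies in $\sV_n$, and
\begin{equation}\label{eq:res}
1+\bigl(\tilde b_{-n},(\xi-A_n)^{-1}\tilde b_{-n}\bigr)=\prod_i\frac{\xi-a_i+n}{\xi-a_i}.
\end{equation}
Indeed, adding $n$ to all entries of $\xi-A_n$ gives a lower triangular matrix with diagonal $\xi-a_i+n$, and the left side is the ratio of the two determinants.

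Now specialize to $\kk[\tau]$ with $a_i=r_i-s_i\tau^2$. Suppose that the residue $r$ occurs $m$ times among the $r_i$, and that $r+n$ is unmarked. At $\tau=0$, the function \eqref{eq:res} has a pole of order $m$ at $r$. So the form is nondegenerate on the $m$-dimensional generalized eigenspace of $A_n$ for $r$. Choose orthogonal bases in all these spaces. By Wick's formula, the monomials in these bases with exponents less than $p$ are orthogonal with nonzero norms. They are generalized eigenvectors of $Q(u)$, counted by the right side of \eqref{eq:lower}.

Over $\kk[\tau]_{(\tau)}$, the module $\tilde\cH$ splits orthogonally according to the eigenvalue of $Q(u)$ at $\tau=0$. This eigenvalue records the column sums of the weight. On each summand, the rank of the form over $\kk(\tau)$ is at least its rank at $\tau=0$. Since $t=\tau^{-2}\notin\Fp$, this proves \eqref{eq:lower}. For $N=1$ both sides specialize to $f(q)$, so they are equal. The statement for rows follows from the symmetry of \eqref{eq:rank} in $\ep_1,\ep_2$.
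\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char} (2)]
Lemma \ref{lem:comp} gives $\ch L(\va)\leq f(q)^N$, and Lemma \ref{lem:lower} gives the opposite inequality.
\end{proof}

The marked columns and rows cut the torus into rectangular blocks. Call $v$ \emph{block-constant} if all the differences
\begin{equation}\label{eq:diff}
v(x-1,y)-v(x,y)\quad(x\text{ unmarked}),\qquad v(x,y-1)-v(x,y)\quad(y\text{ unmarked})
\end{equation}
vanish. For $v=v(\vl)$ they count rows or columns of $\vl$ which end at a given place, so they are nonnegative.

\begin{proposition}\label{prop:link}
In Lemma \ref{lem:comp}, $m_v\neq0$ implies that $v$ is block-constant.
\end{proposition}

\begin{proof}
Fix an unmarked column $x$ and put $d(v)=\sum_y(v(x-1,y)-v(x,y))$. On $\sy_{r_i,n}$ it takes the value $1$ if $r_i+n\equiv x$, and $0$ otherwise. Let $\eta>0$. By the case $N=1$ of Lemma \ref{lem:lower}, the maximum of $d-\eta|\cdot|$ on the weights of $\Phi_{\va}$ is
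\[
(p-1)\sum_i\ \sum_{n\geq1,\ r_i+n\equiv x}\max(1-\eta n,0).
\]
Since $\va'$ has the same columns as $\va$, Lemma \ref{lem:lower} shows that some weight of $\chi_{\va'}$ attains this value. From $\bx^v\chi_{\va'}\leq\Phi_{\va}$ we get $d(v)\leq\eta|v|$. Letting $\eta\to0$ gives $d(v)\leq0$. All terms of $d(v)$ are nonnegative, so they vanish. The same argument applies to rows.
\end{proof}

We also need the weights of the singular vectors for $N=1$. Let $\delta$ be the constant function $1$. Let $\mathrm{Col}_{r,n}$ be the sum of the indicator functions of the columns $r,\ldots,r+n-1$, and define $\mathrm{Row}_{s,n}$ likewise.

\begin{lemma}\label{lem:center}
For $N=1$ and $a=r\ep_1+s\ep_2$ we have $Z_a=C_a\chi_a$, where
\[
C_a^{-1}=\prod_{m\geq1}(1-\bx^{m\delta})\prod_{p\nmid n}(1-\bx^{\mathrm{Col}_{r,n}})(1-\bx^{\mathrm{Row}_{s,n}}).
\]
\end{lemma}

\begin{proof}
The Fock module is free over the polynomial ring of singular vectors in Example \ref{ex:small}, and the quotient by the augmentation ideal is $L(a)$. The space of singular vectors is weight-graded, being the joint kernel of the words which lower the degree. Multiplication by a singular vector commutes with all words. So the ring is weight-graded and acts homogeneously, and we may choose homogeneous generators. There are two in degree $pn$ if $p\nmid n$, and one if $p\mid n$.

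By Fact \ref{fact:NS}, the weight $v$ of a singular vector satisfies $\nabla v=0$. So $v(x,y)$ is a function of $x$ plus a function of $y$, and it is determined by its row and column sums. By Lemma \ref{lem:lower},
\[
\bar Z_a/\bar\chi_a=\prod_{p\nmid n}(1-\sy_{r,n}^p)^{-1}\prod_{n\geq1}(1-\sy_{r,pn})^{-1}.
\]
Thus in degree $pn$ one generator has uniform column sums. If $p\nmid n$, the other has the column sums of $\mathrm{Col}_{r,n}$. The same holds for rows. A generator with uniform sums in both directions has weight in $\ZZ\delta$, which forces $p\mid n$. This determines all the weights.
\end{proof}

\section{Proof of Theorem \ref{thm:char} (3)}\label{sec:char}

Let $N\geq2$, and let $\vr,\vs$ be alcove points. Extend them by $r_{i+N}=r_i+p$ and $s_{i+N}=s_i+p$. The blocks are the rectangles $[r_i,r_{i+1})\times[s_j,s_{j+1})$, with \emph{colors} $(i,j)\in(\ZZ/N)^2$. For a series $g$, let $g^\flat$ be the sum of its terms of block-constant weight. For a partition $\lambda$, let $v_\lambda$ be the weight of the $N$-tuple whose $i$-th member is the union of the blocks $(i+x,i+y)$ with $(x,y)\in\lambda$.

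\begin{proposition}\label{prop:basic}
We have $\chi_{\va}^\flat=\prod_{m\geq1}(1-\bx^{m\delta})\sum_\lambda\bx^{v_\lambda}$.
\end{proposition}

This may be viewed as a modular analogue of Lusztig's Frobenius pullback. We use the following result.

\begin{fact}[\cite{DKK,BK}]\label{fact:basic}
Consider the lattice in the basic representation of $\widehat{\mathfrak{sl}}_N$ generated by the divided powers of the Chevalley generators. Its Shapovalov form is nondegenerate modulo every prime not dividing $N$.
\end{fact}

\begin{proof}[Proof of Proposition \ref{prop:basic}]
\emph{Step 1: contraction of the blocks.}
Let $v$ be block-constant, and take a point $V=\bigoplus V_{x,y}$ of $\cM^\Gamma(v)$. If $x$ is unmarked, the equations with target in column $x$ read $B_1B_2=B_2B_1$. Since $I(W)$ generates $V$, it follows that $B_1:V_{x-1,y}\to V_{x,y}$ is surjective, hence bijective. The same holds for $B_2$ and unmarked rows.

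Use these commuting isomorphisms to identify the spaces within each block. The parallel arrows between two adjacent blocks then coincide, and the only remaining equations are those at the corners $(r_i,s_j)$. Thus $\cM^\Gamma(v)\cong\cX(v)$, where $\cX$ is the space of ADHM data graded by $(\ZZ/N)^2$ with framing in the colors $(i,i)$. This is the fixed locus of a subgroup $\mu_N\times\mu_N\subset T$. We compute its intersection form.

\emph{Step 2: a spanning set.}
Say that the color $(i,i')$ has residue $i-i'\in\ZZ/N$. Let $\mathbf m\neq0$ be a dimension vector supported on the colors of one residue $j$. Let
\[
\cX(v)\xleftarrow{\ \pi_1\ }\fP\xrightarrow{\ \pi_2\ }\cX(v+\mathbf m)
\]
be the Hecke correspondence of Appendix \ref{app:moduli}. For a monomial $g$ in the Chern classes of the graded pieces of the bundle $S$, put $E_{\mathbf m,g}=\pi_{2*}g\,\pi_1^*$. Its adjoint is $F_{\mathbf m,g}=\pi_{1*}g\,\pi_2^*$. We claim that products of the $E_{\mathbf m,g}$ applied to $1$ span $H_c^*(\cX;\ZZ)$. The argument is Nakajima's \cite[\S13.3]{Na}.

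This group is spanned by classes of subvarieties of the core. Let $\operatorname{Soc}_jV$ be the part of residue $j$ of $\ker B_1\cap\ker B_2\cap\ker J$. At each point of the core with $V\neq0$, some $\operatorname{Soc}_jV$ is nonzero. Over the open set $\operatorname{Soc}_j=0$, the map $\pi_1$ is a product of Grassmann bundles with tautological bundle $S$. Its total space is mapped by $\pi_2$ isomorphically onto the locus $\dim\operatorname{Soc}_j=\mathbf m$ \cite[\S5.4]{Na}.

Take a subvariety of the core with $\dim\operatorname{Soc}_j=\mathbf m$ generically. By the description of the Chow groups of a Grassmann bundle, its class is a combination of classes $E_{\mathbf m,g}\alpha$ and of cycles on which $\operatorname{Soc}_j$ is larger. The claim follows by induction on $\dim V$ and descending induction on $\dim\operatorname{Soc}_j$.

\emph{Step 3: localization.}
We compute the pairings of these classes equivariantly for the subtorus $T_0$ given by $\ep_1=\hbar$, $\ep_2=-\hbar$, $a_i=0$, and then put $\hbar=0$. Call a $T$-fixed point \emph{diagonal} if it is $(\lambda,\ldots,\lambda)$. We claim that a compactly supported $T_0$-equivariant class restricts to zero at every non-diagonal point $\vl$.

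For some $i\in\ZZ/N$ we have $\lambda^{(i)}\not\subset\lambda^{(i+1)}$. Take the largest $y$ with $\lambda^{(i)}_y>\lambda^{(i+1)}_y$, and put $x=\lambda^{(i+1)}_y$. By \eqref{eq:weights}, the box $(x,y)$ gives the tangent weight $\ep+a_i-a_{i+1}$. It is trivial on $\mu_N\times\mu_N$ and on $T_0$. It is positive on the cocharacter $\ep_1=\ep_2=1$, $a_i=0$.

At a diagonal point the $T_0$-weights are $\pm\hbar$ times hook lengths, so diagonal points are isolated in $\cX^{T_0}$. Hence the component of $\cX^{T_0}$ through $\vl$ has a positive tangent weight at each of its $T$-fixed points. This is impossible for a compact component, which has a sink. So the component has $H^0_c=0$, and the claim follows.

Now apply the localization formula with \eqref{eq:Hecke}. At a diagonal point, each addable or removable box of $\lambda$ of residue $j$ occurs exactly once in each color of residue $j$. Identify a box $(x,y)$ with $(x-y)\hbar$. For a set $S$ of addable boxes of residue $j$, put
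\[
\rho(\lambda,S)=\prod_{z\in S}\frac{\prod_{z'\in\Rem_j(\lambda)}(z'-z)}{\prod_{z'\in\Add_j(\lambda)\setminus S}(z'-z)} .
\]
The boxes have distinct values, so all denominators in the localization formula at a diagonal point stay nonzero on $T_0$. By the claim, only diagonal points contribute. They contribute only if $\mathbf m$ has the same value $m$ on all $N$ colors of residue $j$. In that case
\[
(F_{\mathbf m,g}\alpha)|_\lambda=\sum_{|S|=m}g\,\rho(\lambda,S)^N\alpha|_{\lambda\cup S},\qquad
(E_{\mathbf m,g}\alpha)|_\mu=\pm\sum_{\lambda\cup S=\mu,\ |S|=m}g\,\rho(\lambda,S)^{-N}\alpha|_\lambda .
\]
Here and below, signs depend only on $j$, $m$ and the numbers of boxes of each residue.

\emph{Step 4: identification of the form.}
Let $z,z'$ be addable boxes of $\lambda$ with residues $j,j'$. Writing $[\cdot]$ for the truth value, we have
\[
\frac{\rho(\lambda\cup z,z')}{\rho(\lambda,z')}=\frac{(z-z')^{2[j=j']}}{(z-z'+\hbar)^{[j+1=j']}(z-z'-\hbar)^{[j-1=j']}} .
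\]
Multiply $\rho(\lambda,z)$ by $-1$ for each box of $\lambda$ of residue $j+1$. The displayed formula shows that the two ways around any square of Young's lattice then give the same product. Also $\rho(\lambda,S)$ is $(-1)^{\binom m2}$ times the product obtained by adding the boxes of $S$ one at a time. Therefore $\rho(\lambda,S)=\pm\nu(\lambda)/\nu(\lambda\cup S)$ for some function $\nu$ with $\nu(\emptyset)=1$.

Apply the map $\alpha\mapsto\sum_\lambda\nu(\lambda)^{-N}\alpha|_\lambda\,\ket{\lambda}$. Up to sign, $E_{\mathbf m,g}$ and $F_{\mathbf m,g}$ become the operators which add and remove $m$ boxes of residue $j$ in all ways, with coefficient $g$. If $g$ has positive degree, this coefficient is divisible by $\hbar$, and the pairing vanishes at $\hbar=0$. If $g=1$, we get the divided powers of the Chevalley generators on the level one Fock space of $\widehat{\mathfrak{sl}}_N$.

So, up to signs and to zero rows and columns, the Gram matrix of our spanning set is the one in Fact \ref{fact:basic}. Its rank modulo $p$ is a weight multiplicity of the basic representation. The character of that representation is the character of the Fock space times $\prod_m(1-\bx^{m\delta})$. Now \eqref{eq:rank} gives the proposition.
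\end{proof}

Let $\widehat{\mathfrak S}_N$ be the group of bijections $w$ of $\ZZ$ with $w(i+N)=w(i)+N$ and $\sum_{i=1}^N(w(i)-i)=0$. Put $a^w_i=r_{w(i)}\ep_1+s_i\ep_2$. Let $\mathbf 1_{r,s}$ be the indicator function of the quadrant $x\geq r$, $y\geq s$ in $\ZZ^2$. The function
\[
\sum_{i\in\ZZ}\bigl(\mathbf 1_{r_i,s_i}-\mathbf 1_{r_{w(i)},s_i}\bigr)
\]
descends to a finitely supported function on the cylinder $\ZZ^2/\ZZ(p,p)$. Let $v_w$ be its pushforward to $\Fp^2$. It is block-constant, and $\va\xrightarrow{v_w}\va^w$. On the cylinder, apply $\nabla$ and pair with $-(x-y)^2/2$. This gives
\begin{equation}\label{eq:deg}
|v_w|=\frac12\sum_{i=1}^N\bigl((r_{w(i)}-s_i)^2-(r_i-s_i)^2\bigr).
\end{equation}

\begin{lemma}\label{lem:paths}
We have $\sum_\lambda\bx^{v_\lambda}=\sum_{w\in\widehat{\mathfrak S}_N}\sgn(w)\,\bx^{v_w}Z^\flat_{\va^w}$.
\end{lemma}

\begin{proof}
We use the cylindric path argument of Gessel and Krattenthaler \cite{GK}. By \eqref{eq:deg} the sum is finite in each degree. A term of $Z^\flat_{\va^w}$ is a tuple of diagrams made of whole blocks. Their boundaries form a $(p,p)$-periodic family of paths along the edges of the blocks. The $i$-th path comes down the line $x=r_{w(i)}$ and leaves along the line $y=s_i$. The exponent of the term, including $v_w$, is the pushforward of $\sum_i(\mathbf 1_{r_i,s_i}-\mathbf 1_{U_i})$, where $U_i$ is the region above the $i$-th path.

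Suppose that two paths meet. Choose the meeting point $(r_k,s_l)$ with $1\leq l\leq N$ for which first $k-l$, and then $l$, is smallest. Exactly two paths meet there. Exchange their initial parts, and do the same at all translates of this point. This involution preserves the exponent and reverses $\sgn(w)$.

In a family without meeting points, $w$ is the identity. Disjointness of neighboring paths then says that $\lambda^{(i)}\subset\lambda^{(i+1)}$ for all $i\in\ZZ/N$, as diagrams of blocks. So all these diagrams are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char} (3)]
Put $C_{\va}=\prod_iC_{a_i}$. We claim that
\begin{equation}\label{eq:refined}
\chi_{\va}=\prod_{m\geq1}(1-\bx^{m\delta})\sum_{w\in\widehat{\mathfrak S}_N}\sgn(w)\,\bx^{v_w}\,C^\flat_{\va^w}\,\Phi_{\va^w}.
\end{equation}
The differences \eqref{eq:diff} are nonnegative on all weights of $C_{\va^w}$ and $\Phi_{\va^w}$. So Lemma \ref{lem:center} gives $Z^\flat_{\va^w}=C^\flat_{\va^w}\Phi^\flat_{\va^w}$. By Proposition \ref{prop:basic} and Lemma \ref{lem:paths}, the two sides of \eqref{eq:refined} therefore have the same block-constant part.

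The weights of $C_{\va^w}$ are killed by $\nabla$. By Proposition \ref{prop:link}, the difference of the two sides has the form $\sum_vn_v\bx^v\chi_{\va'}$, where $n_v\in\ZZ$, each $v$ is block-constant, and $\va\xrightarrow{v}\va'$. Recall that $v$ determines $\va'$. If some $n_v$ were nonzero, a term with minimal $|v|$ would contribute $n_v\bx^v$ to the block-constant part. This proves \eqref{eq:refined}.

Now put $\bx^v=q^{|v|}$. The weight $\mathrm{Col}_{r_i,n}$ is block-constant exactly when $r_i+n$ is marked, and similarly for rows. Hence $1/C^\flat_{\va^w}$ becomes
\[
(q^{p^2};q^{p^2})_\infty^N\prod_{1\leq i<j\leq N}\bigl(q^{p(r_j-r_i)},q^{p(p-r_j+r_i)},q^{p(s_j-s_i)},q^{p(p-s_j+s_i)};q^{p^2}\bigr)_\infty
\]
for every $w$. By \eqref{eq:deg} we have $\sum_w\sgn(w)q^{|v_w|}=(q;q)_\infty^{N-1}M_{\vr,\vs}(q)$. Finally $\Phi_{\va^w}$ becomes $f(q)^N$, and
\[
f(q)=\frac{(q^p;q^p)^2_\infty}{(q;q)_\infty(q^{p^2};q^{p^2})_\infty}.
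\]
Substituting these into \eqref{eq:refined} gives \eqref{eq:main}.
\end{proof}

\appendix

\section{Instanton moduli spaces}\label{app:moduli}

We follow \cite{NY,Na}. Let $W=\mathbb{C}^N$. The smooth variety $\cM(N,n)$ parametrizes $n$-dimensional spaces $V$ with maps $B_1,B_2:V\to V$, $I:W\to V$ and $J:V\to W$, such that $[B_1,B_2]+IJ=0$ and $I(W)$ generates $V$ under $B_1,B_2$. The torus $T=(\mathbb{C}^\times)^{N+2}$ acts with fixed points $\vl$. We normalize the action so that the weights of the dual tautological bundle at $\vl$ are the contents.

Write $V=\sum e^\gamma$ for the sum over the contents, $W=\sum e^{a_i}$, and $(e^\gamma)^*=e^{-\gamma}$. The tangent character is $T_{\vl}=V^*W+e^\ep W^*V-\nabla V^*V$. Its weights come in pairs $w,\ep-w$, where
\begin{equation}\label{eq:weights}
w=a_k-a_i+(\lambda^{(k)}_y-x)\ep_1-(\lambda^{(i)\prime}_x-y-1)\ep_2,\qquad 1\leq i,k\leq N,\quad(x,y)\in\lambda^{(i)} .
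\end{equation}

The \emph{core} $\fL$ is the projective subvariety where $B_1,B_2$ are nilpotent and $J=0$. It is homotopy equivalent to $\cM(N,n)$, so $H^*_{T,c}(\cM)\cong H^T_*(\fL)$. A generic cocharacter with $\ep_1,\ep_2>0$ and $\ep>|a_i-a_k|$ splits $T_{\vl}$ into positive and negative parts $T^\pm_{\vl}$. It also paves $\fL$ by cells equivariantly isomorphic to the $T^-_{\vl}$. The classes of their closures form a basis. Its matrix of restrictions to the fixed points is triangular, with the Euler classes $e(T^+_{\vl})$ on the diagonal.

For a finite subgroup $\Gamma\subset T$, the fixed locus parametrizes data graded by the characters of $\Gamma$. Here $B_1,B_2,I,J$ have degrees $\ep_1,\ep_2,0,\ep$, and $W$ has degrees $a_i$. The part with graded dimension $v$ is $\cM^\Gamma(v)$. Its core is paved by the fixed parts of the cells.

The \emph{Hecke correspondence} $\fP$ parametrizes a graded point $V'$ together with a graded subspace $S\subset\ker B_1\cap\ker B_2\cap\ker J$ of given dimension. Its projections to $V=V'/S$ and to $V'$ are proper. It is smooth \cite[\S5.3]{Na}. Indeed, the ADHM equation takes values in $\operatorname{Hom}(V,V')$, and a covector annihilating its differential is a map $V'\to V$ which intertwines $B_1,B_2$ and kills $I(W)$, hence is zero. So the tangent character is the $\Gamma$-invariant part of $V'^*W+e^\ep W^*V-\nabla V'^*V-S^*S$.

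Identify boxes with their contents. Using $W-\nabla V=\sum_{z\in\Add(\vl)}e^z-\sum_{z\in\Rem(\vl)}e^{z+\ep}$, we obtain at a fixed point $\vm=\vl\cup S$ the $\Gamma$-invariant parts of
\begin{equation}\label{eq:Hecke}
\begin{aligned}
T_{\vl}-T\fP&=\sum_{z\in S}\Bigl(\sum_{z'\in\Rem(\vl)}e^{z'-z+\ep}-\sum_{z'\in\Add(\vl)\setminus S}e^{z'-z}\Bigr),\\
T_{\vm}-T\fP&=\sum_{z\in S}\Bigl(\sum_{z'\in\Add(\vm)}e^{z-z'+\ep}-\sum_{z'\in\Rem(\vm)\setminus S}e^{z-z'}\Bigr).
\end{aligned}
\end{equation}

\section{Jack functions}

Let $P_\lambda$ be the monic Jack functions with parameter $t$. They are orthogonal for the form in which the power sums $\mathsf p_\lambda$ are orthogonal with squared norms $z_\lambda t^{\ell(\lambda)}$ \cite[VI.10]{Mac}.

\begin{lemma}\label{lem:Jack}
In the basis $t^{-\ell(\mu)/2}\mathsf p_\mu$, the line spanned by $P_\lambda$ tends to the line spanned by $\mathsf p_\lambda$ as $t\to+\infty$.
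\end{lemma}

\begin{proof}
In this limit $P_\lambda$ tends to the monomial symmetric function. So the coefficient of $P_\lambda$ in $\mathsf p_\lambda$ tends to $\prod_jm_j!$. In terms of arm and leg lengths,
\[
\langle P_\lambda,P_\lambda\rangle=\prod_{\text{boxes}}\frac{t\cdot\mathrm{arm}+\mathrm{leg}+t}{t\cdot\mathrm{arm}+\mathrm{leg}+1}\sim t^{\ell(\lambda)}\prod_j\frac{j^{m_j}}{m_j!}.
\]
Hence $\langle\mathsf p_\lambda,P_\lambda\rangle^2/(\langle\mathsf p_\lambda,\mathsf p_\lambda\rangle\langle P_\lambda,P_\lambda\rangle)\to1$. In the given basis the form is positive definite and independent of $t$, so the lemma follows.
\end{proof}

\begin{fact}[{\cite[Theorem 2]{NS}}]\label{fact:NS}
Let $N=1$. For $m,n\geq1$ put $\mathcal L_{mn}=b_{m-n}$ if $m\neq n$, and $\mathcal L_{nn}=n\ep$. Then the series in $u^{-1}$
\[
u-a-\sum_{m,n\geq1}b_{-m}\bigl[(u-a-\mathcal L)^{-1}\bigr]_{mn}b_n
\]
acts on $\ket{P_\lambda}$ by $Y_\lambda(u)$. Its coefficients are integral in the bosons, so it acts by $u-a$ on singular vectors in any characteristic.
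\end{fact}

\end{document}
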